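\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\A{\mathbb{A}}
\def\OO{\mathcal{O}}
\def\KK{\mathcal{K}}
\def\pp{\mathfrak{p}}
\def\PP{\mathfrak{P}}
\def\U{\mathrm{U}}
\def\SU{\mathrm{SU}}
\def\PU{\mathrm{PU}}
\def\sym{\mathfrak{S}}
\newcommand{\ps}[2]{\langle #1,#2\rangle}

\newtheorem{theor}{Theorem}[section]
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theor]{Remark}

\title[Arithmetic images of the braid groups]{Arithmetic images of the braid groups inside the unitary Temperley--Lieb algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, at a root of unity of order $9$ or $12$, the unitary Jones
representations of the braid group on $n\geq 9$ strands have arithmetic
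image, both separately and jointly. The non-trivial images are cocompact
lattices of higher rank. We deduce that the $\mathrm{SO}(3)$ quantum
representation of level $9$ has arithmetic image for every surface, of any
genus, with at least nine marked points of color $6$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a root of unity $\alpha$ of order $e\geq 3$, and set $K=\Q(\alpha)$,
$F=\Q(\alpha+\alpha^{-1})$ and $\OO=\Z[\alpha]$. The braid group $B_n$ maps
to the Temperley--Lieb algebra $TL_n(\alpha)$. The quotient of this algebra
by the radical of the Markov trace is semisimple, and its simple modules are
the \emph{unitary Jones representations}
$$V_{n,c},\qquad 0\leq c\leq \min(n,e-2),\quad c\equiv n \bmod 2 ,$$
where $c=n-2j$ corresponds to the partition $[n-j,j]$ (see \cite{J,W}).
They compute the Jones polynomial at $\alpha$, and they are the genus $0$
case of the Witten--Reshetikhin--Turaev representations of mapping class
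groups. Each $V_{n,c}$ is a $K$-vector space with an invariant
$\OO$-lattice $L_{n,c}$ and an invariant hermitian form, which is definite
for $\alpha=\exp(2i\pi/e)$.

Much is known about various closures of the image of $B_n$. Its topological
and Zariski closures were determined in \cite{FLW,Ku}. Its images over finite
fields were computed in the semisimple case by Brunat and Marin \cite{BM},
and for Hecke algebras in \cite{BMM}. For mapping class groups, see
\cite{MR,DGS}. These results do not say whether the image itself is
\emph{arithmetic}, that is, of finite index in the unitary group of the
lattice, or \emph{thin}, that is, Zariski dense of infinite index. McMullen
\cite{Mc} asked this for the Burau representation, and the question for
quantum representations is stated by Funar and Pitsch \cite{FP}. For few
strands, the work of Deligne and Mostow \cite{DM} provides some lattices of
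rank one. For many strands there is the following theorem \cite{V1}.

\begin{theor}[Venkataramana]
If $n>2e$, the image of $B_n$ in the reduced Burau representation at
$\alpha$ is an arithmetic group.
\end{theor}

Its proof rests on unipotent elements. In that range the Burau
representation is not one of the $V_{n,c}$, and the method cannot reach
them: their hermitian forms are anisotropic, so $\U(L_{n,c})$ has no
non-trivial unipotent element. This obstacle is pointed out in \cite{FP}.
Our main result answers the question at two levels.

\begin{theor}\label{main}
Let $e\in\{9,12\}$ and $n\geq 9$. The image of $B_n$ in
$\prod_c\U(V_{n,c})$ contains a product of congruence subgroups of the
groups $\SU(V_{n,c})$. In particular, it has finite index in
$\prod_c\U(L_{n,c})$.
\end{theor}

At level $9$ the result extends to every genus. We use the
$\mathrm{SO}(3)$ theory of \cite{BHMV}, whose colors are $0,2,4,6$.

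\begin{theor}\label{surf}
Let $\Sigma$ be a closed connected oriented surface of genus $g\geq0$ with
colored marked points, at least nine of which have color $6$. The group of
color-preserving mapping classes of $\Sigma$ has arithmetic image in the
$\mathrm{SO}(3)$ quantum representation $V(\Sigma)$ of level $9$.
\end{theor}

We have found in the literature no level at which quantum representations of
unbounded dimension and infinite image were known to be arithmetic. Here are
some consequences.

\begin{cor}\label{coro}
Let $V$ be a space $V_{n,c}$ with $c<n$ as in Theorem~\ref{main}, or a
space $V(\Sigma)$ as in Theorem~\ref{surf}.
\begin{enumerate}
\item The projective image in $\PU(V)$ is an irreducible cocompact lattice
in a semisimple Lie group of real rank at least $2$. Its non-trivial normal
subgroups have finite index.
\item Let $W\subset V_{n,c}$ be a $K$-subspace which is indefinite at some
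real place. The braids acting exactly as the identity on $W^\perp$, and with
determinant $1$ on $W$, have dense image in the compact group
$\SU(W\otimes\C)$ attached to $\alpha=\exp(2i\pi/e)$.
\item If $g\geq2$, the kernel of the projective representation $V(\Sigma)$
is not generated by powers of Dehn twists.
\end{enumerate}
\end{cor}

The restriction to two levels comes only from the first step of the proof.
For every level divisible by $3$, we reduce the whole problem to a single
Burau representation.

\begin{theor}\label{crit}
Let $e\geq9$ be a multiple of $3$, and let $\ell$ be the least odd prime
not dividing $e$. If $B_{\ell+1}$ has arithmetic image in the reduced Burau
representation at $\alpha$, then the conclusion of Theorem~\ref{main} holds
for all $n\geq 2\ell-1$.
\end{theor}

Section~\ref{prel} collects facts on arithmetic unitary groups.
Section~\ref{red} derives the results above from two generation theorems,
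which are proved in Section~\ref{gen}. To state them, let $K/F$ be any CM
extension, $v_0$ a real place of $F$, and $V$ an anisotropic hermitian space
over $K$. For a subspace $W$, we let $\SU(W)$ act trivially on $W^\perp$.
Given $\Gamma\leq\U(V)$, we say that $W$ is
\begin{itemize}
\item \emph{full} (for $\Gamma$) if $\Gamma$ contains a congruence subgroup
of $\SU(W)$;
\item \emph{large} if its signature $(p,q)$ at $v_0$ satisfies $p,q\geq2$;
\item \emph{very large} if it is large and $\dim W\geq5$.
\end{itemize}
Unless another place is named, signs, signatures and the word
\emph{indefinite} refer to $v_0$.

\begin{theor}\label{glue}
Assume that $V$ is large. If two distinct hyperplanes of $V$ are full and
their intersection is indefinite, then $V$ is full.
\end{theor}

\begin{theor}\label{sum}
If $V$ is a sum of very large full subspaces, then it is the orthogonal
direct sum of its maximal very large full subspaces.
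\end{theor}

Venkataramana \cite{V2} uses an inductive step like Theorem~\ref{glue} for
isotropic forms, which he proves with unipotent radicals; see also
\cite{CV}. Our proof uses strong approximation on spheres instead, in the
spirit of Kneser's work on anisotropic spin groups \cite{Kn}. The plan of
starting from the Burau representation and following the branching rule is
the one used over finite fields in \cite{BM}. Over $\OO$ there is a new
difficulty: one must find braids that act trivially on some of the $V_{n,c}$
before knowing anything about the image there. This is where we use that $3$
divides $e$.

\begin{remark}
We prove nothing at prime levels, nor for surfaces without marked points,
and we verify the hypothesis of Theorem~\ref{crit} only for $e=9$ and
$e=12$.
\end{remark}

\section{Preliminary results}\label{prel}

All hermitian spaces are anisotropic, so all subspaces are non-degenerate.
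We write $\SU(W)$ for the group of $F$-points and $\SU(W)(R)$ for the points
over an $F$-algebra $R$. Let $\A_f$ be the ring of finite adeles of $F$, and
$\A'$ the ring of adeles without the component at $v_0$. A congruence
subgroup is the intersection of $\SU(W)$ with a compact open subgroup of
$\SU(W)(\A_f)$. Subspaces and $\Gamma$-translates of full subspaces are
full. If $L\subset W$ is a lattice, determinants of elements of $\U(L)$ are
roots of unity, so $\SU(L)$ has finite index in $\U(L)$.

Besides the theorems of Witt and Hasse--Minkowski, we use three classical
results.
\begin{itemize}
\item \emph{Strong approximation} \cite[Theorem 7.12]{PlR}. If $W$ is
indefinite, $\SU(W)$ is dense in $\SU(W)(\A')$. Its congruence subgroups are
then Zariski dense, hence absolutely irreducible on $W$.
\item \emph{The normal subgroup theorem} \cite[Chapter IV]{Ma}. If $W$ is
large, a non-central normal subgroup of an arithmetic subgroup of $\SU(W)$
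has finite index.
\item \emph{The congruence subgroup property.} If $W$ is large, every
arithmetic subgroup of $\SU(W)$ contains a congruence subgroup. Indeed, for
hermitian forms of dimension at least $4$ over a quadratic extension, in
rank at least $2$, the congruence kernel is central and dual to the
metaplectic kernel \cite[\S9.5]{PlR}. The latter is trivial by the main
theorem of \cite{PrR}, because $\SU(p,q)$ is not simply connected.
\end{itemize}

\begin{lemma}\label{orbit}
Let $\KK\leq\SU(W)(\A_f)$ be compact open, and let $x,y\in W$ be non-zero
with $x^\perp\cap W$ indefinite. If $y\in\KK x$, then
$y\in(\SU(W)\cap\KK)x$.
\end{lemma}
\begin{proof}
By Witt's theorem $y=gx$ with $g\in\SU(W)$. The open set $g^{-1}\KK$ meets
the adelic stabilizer of $x$. By strong approximation it contains a rational
element $h$ of this stabilizer. Then $gh\in\KK$ and $ghx=y$.
\end{proof}

\begin{lemma}\label{normal}
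Assume that $V$ is large and full for $\Gamma$, and that $\Gamma$ preserves
a lattice. Then $V$ is full for every normal subgroup $N$ of $\Gamma$ that
does not consist of scalars.
\end{lemma}
\begin{proof}
The group $\Lambda=\Gamma\cap\SU(V)$ is arithmetic and Zariski dense, so
$[N,\Lambda]\leq N\cap\Lambda$ is not central. Apply the normal subgroup
theorem and the congruence subgroup property.
\end{proof}

\begin{lemma}\label{product}
Let $\rho_1,\dots,\rho_s$ be unitary representations of a group $G$ on
$V_1,\dots,V_s$. Assume that $V_1$ is large and full for $\rho_1(G)$, and
that $\rho_1(G)$ preserves a lattice. If $\rho_1(\ker\rho_i)$ is non-scalar
for every $i>1$, then $V_1$ is full for the image of $G$ in
$\U(\bigoplus V_i)$.
\end{lemma}
\begin{proof}
If two normal subgroups $N,N'$ of $G$ are non-scalar on $V_1$, their images
contain congruence subgroups by Lemma~\ref{normal}, so
$[N,N']\leq N\cap N'$ is non-scalar on $V_1$. Hence
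$\bigcap_{i>1}\ker\rho_i$ is non-scalar on $V_1$, and Lemma~\ref{normal}
applies to it.
\end{proof}

\begin{lemma}\label{perm}
An automorphism with at most two eigenvalues, not opposite to each other,
which permutes the summands of a direct sum, preserves each of them.
\end{lemma}
\begin{proof}
Along a cycle of $j$ summands, the spectrum is stable under multiplication
by the $j$-th roots of unity.
\end{proof}

\section{Proofs of Theorems~\ref{main}, \ref{surf} and~\ref{crit}}\label{red}

Theorems~\ref{glue} and~\ref{sum} are taken for granted in this section, and
$e\geq9$ is a multiple of $3$.

\subsection{Technical preliminaries}\label{tech}

We normalize the Artin generators by $(\sigma_i-1)(\sigma_i+\alpha)=0$, so
that $V_{n,n}$ is trivial. This differs from \cite{BM} by a sign. Set
$V_{n,c}=0$ for labels out of range. We use the following standard
properties of the path model \cite{J,W}.
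\begin{enumerate}
\item[(J1)] The $V_{n,c}$ are absolutely irreducible, and the restriction of
$V_{n,c}$ to $B_{n-1}$ is $V_{n-1,c-1}\oplus V_{n-1,c+1}$. This sum is
orthogonal, and the form restricts to a multiple of the form of each
summand.
\item[(J2)] The generator $\sigma_n$ is trivial on the summands
$V_{n-1,c\pm2}$ of $V_{n+1,c}$. If $1\leq c\leq e-3$, the remaining summand
is $V_{n-1,c}\otimes M$, where $M$ has a basis indexed by the two
intermediate labels $c\pm1$. There $\sigma_n$ acts through $M$, by a matrix
with non-zero off-diagonal entries.
\item[(J3)] The full twist $T_n=(\sigma_1\cdots\sigma_{n-1})^n$ acts on
$V_{n,n-2j}$ by $\alpha^{j(n+1-j)}$. Hence, when both summands in (J1) are
non-zero, the two eigenvalues of $T_{n-1}$ on $V_{n,c}$ have ratio
$\alpha^{c+1}$.
\end{enumerate}

For $n<e$, the space $V_{n,n-2}$ is the reduced Burau representation. It has
a basis $v_1,\dots,v_{n-1}$ in which $\ps{v_i}{v_i}$ equals $1$ for odd $i$
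and $2+\alpha+\alpha^{-1}$ for even $i$, $\ps{v_i}{v_{i+1}}=-1$, the other
products vanish, and
$$\sigma_i(x)=x-(1+\alpha)\frac{\ps{x}{v_i}}{\ps{v_i}{v_i}}\,v_i .$$
Consider the place $\alpha\mapsto\exp(2i\pi k/e)$, with $0<k<e/2$. After a
real rescaling, the Gram matrix has $2\cos(\pi k/e)$ on the diagonal and
$-1$ next to it. Its eigenvalues are $2\cos(\pi k/e)-2\cos(\pi j/n)$ for
$0<j<n$. Therefore
\begin{equation}\label{sign}
\text{the negative index of $V_{n,n-2}$ at this place is }\lfloor nk/e\rfloor .
\end{equation}
We let $v_0$ be the place given by $k=(e-1)/2$, $e/2-1$ or $e/2-2$,
according as $e$ is odd, divisible by $4$, or neither. Then
$1/3<k/e<1/2$. Thus $V_{3,1}$ is indefinite, and $V_{6,4}$ has signature
$(3,2)$ and is very large. By (J1), every non-zero $V_{n,c}$ with $n\geq3$
and $c<n$ contains $V_{3,1}$, and so is indefinite.

\subsection{The case of $[n-1,1]$}

In this subsection $e\in\{9,12\}$, so that $\mu=k/e$ is $4/9$ or $5/12$. For
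four strands the real rank is one and the congruence subgroup property is
not available. We determine the image by comparing covolumes.

\begin{lemma}\label{base}
The space $V_{4,2}$ is full for the image $\Gamma$ of $B_4$ in
$\U(V_{4,2})$.
\end{lemma}
\begin{proof}
The element $-\alpha$ has order $18$ or $12$. It generates the group $\mu_K$
of roots of unity of $K$, and $1+\alpha$ is a unit. So $\Gamma$ preserves
$L=\bigoplus\OO v_i$. This lattice has the orthogonal basis
$v_1,v_3,w=v_1+v_2+v_3$, with norms $1,1,\alpha+\alpha^{-1}$. It has
signature $(2,1)$ at $v_0$ and is definite at the other real places. We
compare the orbifold Euler characteristics of $\PU(L)$ and of the
projective image $P\Gamma\leq\PU(L)$.

At $v_0$, the projective action of the pure braid group is the
Deligne--Mostow monodromy with weights $(\mu,\mu,\mu,\mu,2-4\mu)$; see
\cite{Mc}. Put $a=1-2\mu$ and $b=3\mu-1$, so that $(a,b)=(1/9,1/3)$ or
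$(1/6,1/4)$. As $1/a$ and $1/b$ are positive integers, this monodromy group
is a lattice by \cite{DM}. The quotient orbifold is
$\overline{\mathcal M}_{0,5}$, with isotropy of order $1/a$ along six
boundary curves and $1/b$ along the other four. The open stratum has Euler
characteristic $2$, and each open boundary curve has Euler characteristic
$-1$. Of the fifteen crossings, three have type $(a,a)$ and twelve have type
$(a,b)$. Since $\sym_4$ acts faithfully on $\overline{\mathcal M}_{0,5}$,
$$\chi(P\Gamma)=\frac{2-6a-4b+3a^2+12ab}{24}=
\begin{cases}13/648&(e=9),\\ 7/288&(e=12).\end{cases}$$
These are two of Livn\'e's lattices; compare \cite{Pa}.

Let $\PP$ be the unique prime of $K$ above $3$. Prasad's volume formula
\cite[1.3, 2.4, 2.5]{PY} and the functional equations give
$$\chi(\SU(L))=3\cdot 4^{-[F:\Q]}\,\zeta_F(-1)\,L_{K/F}(-2)\cdot\varepsilon ,$$
where $\varepsilon$ is a product of local factors.

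For $e=9$ the lattice $L$ is unimodular. Its local stabilizers are
hyperspecial, except at the ramified prime, where the stabilizer is a
maximal parahoric subgroup. So $\varepsilon=1$. The values, computed from
generalized Bernoulli numbers, are $\zeta_F(-1)=-1/9$ and
$L_{K/F}(-2)=-104/27$. This gives $13/648$.

For $e=12$ the extension $K/F$ is unramified at the finite places, and
$\alpha+\alpha^{-1}=\sqrt3$. The only non-hyperspecial stabilizer is a
maximal parahoric subgroup at the inert prime $\sqrt3$, so
$\varepsilon=3^2-3+1=7$. Here $\zeta_F(-1)=1/6$ and $L_{K/F}(-2)=1/9$. This
gives $7/288$.

The determinant maps $\U(L)$ onto $\mu_K$, and $\mu_K$ is also the group of
scalars of $\U(L)$. Hence $\chi(\PU(L))=\chi(\SU(L))=\chi(P\Gamma)$, that is,
$\U(L)=\mu_K\Gamma$.

Now let $g\in\SU(L)$ be congruent to $1$ modulo $\PP$, and choose
$\zeta\in\mu_K$ with $\zeta g\in\Gamma$. We claim that
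$\zeta\equiv1\bmod\PP$. For $e=12$, this holds because $\Gamma$ fixes $w$
modulo $\PP$. For $e=9$, the action of $\Gamma$ on $L/\PP L$ has for image a
non-abelian quotient of $\sym_4$, whose center is trivial. So the order of
$\zeta$ is a power of $3$, and $\zeta$ is a power of $\alpha^4$. But
$\alpha^4$ is the image of $T_4$. Hence $g\in\Gamma$.
\end{proof}

\begin{prop}\label{burau}
For $n=5,6$, the space $V_{n,n-2}$ is full for the image of $B_n$ in
$\U(V_{n,n-2})$.
\end{prop}
\begin{proof}
By \eqref{sign} the signatures are $(2,2)$ and $(3,2)$. The group $B_{n-1}$
acts on the span of $v_1,\dots,v_{n-2}$ by its Burau representation, and
trivially on the orthogonal line. So this hyperplane is full, by
Lemma~\ref{base} or by the case $n=5$. Its translate spanned by
$v_2,\dots,v_{n-1}$ is full too. Their intersection contains the indefinite
plane spanned by $v_2,v_3$, and Theorem~\ref{glue} applies.
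\end{proof}

Since $\ell=5$ for $e=9$ and $e=12$, Theorem~\ref{main} follows from
Proposition~\ref{burau} and Theorem~\ref{crit}.

\subsection{Induction step}\label{ind}

We now prove Theorem~\ref{crit}. Call a pair $(n,c)$ \emph{good} if
$V_{n,c}$ is very large and is full for the image of $B_n$ in
$\U(\bigoplus_dV_{n,d})$. The congruence subgroup must thus be realized by
braids that act trivially on all the other $V_{n,d}$.

\begin{lemma}\label{seed}
Under the hypothesis of Theorem~\ref{crit}, the pair $(\ell+1,\ell-1)$ is
good.
\end{lemma}
\begin{proof}
Put $m=\ell+1$. Then $6\leq m<e$, because $e\geq9$ is divisible by all odd
primes less than $\ell$. The space $V_{m,m-2}$ contains $V_{6,4}$, so it is
very large. By the hypothesis and the congruence subgroup property, it is
full for the image of $B_m$ in $\U(V_{m,m-2})$. By Lemma~\ref{product} it
suffices to find, for each label $c\neq m-2$, a braid that is trivial on
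$V_{m,c}$ and non-scalar on $V_{m,m-2}$.

If $0<c<m-2$, then $c+1$ is odd and $1<c+1<\ell$. Let $p$ be a prime factor
of $c+1$; it divides $e$. If $c=0$ or $c=m$, then $V_{m,c}$ is irreducible
under $B_{m-1}$, and we take $p=3$. In all cases $z=T_{m-1}^{e/p}$ is scalar
on $V_{m,c}$ by (J3). So $[z,\sigma_{m-1}]$ is trivial on $V_{m,c}$.

On $V_{m,m-2}$ the eigenvalues of $z$ have ratio $\alpha^{\ell e/p}\neq1$,
and $z$ is a scalar multiple of a complex reflection. It commutes with
$B_{m-1}$, so by Schur's lemma it does not commute with $\sigma_{m-1}$. The
commutator is therefore non-trivial and fixes a subspace of codimension $2$
pointwise. It is not scalar.
\end{proof}

\begin{prop}\label{step}
Let $n\geq6$ and let $(n,c)$ be good. If $d=c\pm1$ and $0\leq d\leq e-2$,
then $(n+1,d)$ is good.
\end{prop}
\begin{proof}
Let $\Delta\leq B_n$ be a subgroup acting on $V_{n,c}$ through a congruence
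subgroup, and trivially on the other modules. By (J1), $V_{n,c}$ is a very
large subspace of $V_{n+1,d}$, full for the image of $B_{n+1}$ in
$\U(V_{n+1,d})$. By irreducibility its translates span $V_{n+1,d}$. The
decomposition given by Theorem~\ref{sum} is permuted by $B_{n+1}$. By
Lemma~\ref{perm} every $\sigma_i$ preserves every summand, so there is only
one summand. Thus $V_{n+1,d}$ is very large, and full for the image of
$B_{n+1}$ in $\U(V_{n+1,d})$.

Let $N_d$ be the normal subgroup of $B_{n+1}$ that acts trivially on all
modules other than $V_{n+1,d}$. By Lemma~\ref{normal}, it remains to see
that $N_d$ is non-scalar on $V_{n+1,d}$. The group $\Delta$ acts trivially
outside $V_{n+1,c\pm1}$. If $c=0$ or $c=e-2$, then $\Delta\leq N_d$ and we
are done.

Otherwise, put $(d',d'')=(c-1,c+1)$ if $c\geq2$, and $(d',d'')=(2,0)$ if
$c=1$. Then $1\leq d'\leq e-3$ and $d'<n-1$, so the summand $V_{n-1,d'}$ of
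$V_{n,c}$ is indefinite. Choose $g\in\Delta$ acting on $V_{n,c}$ as an
element $u\neq1$ of $\SU(V_{n-1,d'})$. We apply (J2). In $V_{n+1,d''}$, the
braid $g$ acts only on the summand $V_{n-1,d'}$, where $\sigma_n$ is
trivial. Hence $[g,\sigma_n]\in N_{d'}$. In $V_{n+1,d'}$, the braid $g$ acts
on $V_{n-1,d'}\otimes M$ as $1+(u-1)\otimes\pi$, where $\pi$ projects onto
one basis vector of $M$. So it does not commute with $\sigma_n$. The
commutator is trivial on the non-zero summand $V_{n-1,d''}$, hence it is not
scalar. This proves that $(n+1,d')$ is good.

Finally take $h\in\Delta$ of infinite order modulo scalars on $V_{n,c}$. On
$V_{n+1,d'}$, the image of $N_{d'}$ has finite index in that of $B_{n+1}$.
So some power $h^j$, $j>0$, acts there as an element $h'$ of $N_{d'}$. Then
$h^jh'^{-1}$ lies in $N_{d''}$ and is non-scalar on $V_{n+1,d''}$.
\end{proof}

By Lemma~\ref{seed} and Proposition~\ref{step}, a pair $(n,c)$ with
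$V_{n,c}\neq0$ is good as soon as $|c-(\ell-1)|\leq n-(\ell+1)$. For
$n\geq2\ell-1$ this covers all labels $c<n$, in view of their parity. As
$\SU(V_{n,n})$ is trivial, Theorems~\ref{crit} and~\ref{main} are proved.
Note that all these $V_{n,c}$ contain $V_{6,4}$.

\subsection{Surfaces}

Let $e=9$ and $C=\{0,2,4,6\}$. The theory of \cite{BHMV}, with $A$ of order
$18$ and $\alpha=A^4$, attaches a hermitian $K$-space to each surface with
colored boundary components and colored framed points. These spaces are
definite for $\alpha=\exp(2i\pi/9)$. We use the following standard
properties.
\begin{enumerate}
\item[(T1)] Cutting along a simple closed curve decomposes the space as an
orthogonal sum over the colors $y\in C$ of the curve. The Dehn twist acts on
the summands by $1,\alpha^2,\alpha^6,\alpha^3$ for $y=0,2,4,6$.
\item[(T2)] A pair of pants colored $y,y',z$ has a space of dimension $1$ if
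$|y-y'|\leq z\leq\min(y+y',14-y-y')$, and of dimension $0$ otherwise. In the
first case we write $z\in y\otimes y'$. In particular
$6\otimes y=\{6-y,8-y\}\cap C$.
\item[(T3)] A disc with $n$ points of color $6$ and boundary color $y$ gives
$V_{n,c}$, where $c\in\{y,7-y\}$ has the parity of $n$, up to a character of
finite order. Indeed, in the Temperley--Lieb category the color $6$ is the
product of the color $1$ and the invertible color $7$.
\end{enumerate}
So a connected surface with at least eight points of color $6$ has a
non-zero space for every coloring of its boundary. Consider the twist about
a curve enclosing one point of color $6$ and one boundary component of color
$y$. It has at most two eigenvalues, and their ratio is $r(y)^{\pm1}$, where
\begin{equation}\label{ratio}
r(0)=1,\qquad r(6)=\alpha^2,\qquad r(2)=\alpha^3,\qquad r(4)=\alpha^4 .
\end{equation}

We work with the linear group generated by the operators of the Dehn twists
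and half twists. Its projective image is that of the mapping class group.
This group preserves a lattice. To see it, represent a basis by fixed linear
combinations of tangles in a handlebody. Up to a root of unity, each matrix
coefficient of a mapping class is then a combination, with fixed
coefficients, of $\mathrm{SO}(3)$ invariants of links in closed
$3$-manifolds. When normalized to take the value $1$ on $S^3$, these
invariants are algebraic integers, at every root of unity of odd order
\cite{BCL}. So the matrix coefficients have bounded denominators.

Fix $n\geq9$. Let $S_t$ be a sphere with $t\geq1$ boundary components and
$n$ points of color $6$. Let $G_t$ be its mapping class group, which fixes
the boundary, and let $V(\mathbf y)$ be the space attached to
$\mathbf y\in C^t$.

\begin{prop}\label{planar}
Each $V(\mathbf y)$ is very large, and is full for the image of $G_t$ in
$\U(\bigoplus_{\mathbf y'\in C^t}V(\mathbf y'))$.
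\end{prop}
\begin{proof}
For $t=1$ this follows from \S\ref{ind} and (T3), using Lemma~\ref{normal}
to remove the characters. For the induction, obtain $S_{t+1}$ by gluing a
pair of pants to $S_t$. For $\mathbf y=(\mathbf x,y_1,y_2)$ we have
$$V(\mathbf y)=\bigoplus_{z\in y_1\otimes y_2}V(\mathbf x,z).$$

\emph{We first show that $V(\mathbf y)$ is full for the image of $G_{t+1}$
in $\U(V(\mathbf y))$.} By induction the summands are very large and full.
By Theorem~\ref{sum}, each maximal very large full subspace is a sum of some
of them. Suppose that the summands $z$ and $z+2$ lie in different maximal
subspaces. Enlarge the new pair of pants to a four-holed sphere by including
one marked point, and give the outer curve the color $u=6-z$. The space of
this four-holed sphere has dimension $2$, with basis indexed by $z$ and
$z+2$, and the space of its complement is non-zero.

The twist enclosing $y_1$ and the marked point preserves each maximal
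subspace, by Lemma~\ref{perm}. So it is diagonal in this basis, as is the
twist enclosing $y_1$ and $y_2$. By the lantern relation the third twist is
diagonal too, and
$$r(y_1)^{\pm1}\,r(y_2)^{\pm1}\,r(u)^{\pm1}=1 .$$
None of $y_1,y_2,u$ is $0$, since the space has dimension $2$. By
\eqref{ratio}, they are $(6,6,4)$, $(2,2,2)$ or $(6,2,4)$ in some order. In
each case (T2) shows that the four-holed sphere has a space of dimension
$1$, a contradiction. So there is a single maximal subspace, and
$V(\mathbf y)$ is full.

\emph{We next separate the colorings.} By Lemma~\ref{product}, we must show
that if the kernel of the action on $V(\mathbf y')$ is scalar on
$V(\mathbf y)$, then $\mathbf y=\mathbf y'$. Under this assumption, the
projective image $P_{\mathbf y}$ is a quotient of the image of $G_{t+1}$ in
$\U(V(\mathbf y'))$. It is infinite and has trivial center. By
Lemma~\ref{normal}, the quotient map induces an isomorphism
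$P_{\mathbf y'}\simeq P_{\mathbf y}$.

These groups are irreducible cocompact lattices of higher rank in the
products of the corresponding non-compact groups $\PU(p,q)$. By Mostow's
rigidity theorem \cite{Mo}, the isomorphism extends to these Lie groups, and
so matches their simple factors. As $F/\Q$ is Galois, the $F$-valued
characters of the two adjoint representations of $G_{t+1}$ differ by an
automorphism $\phi$ of $F$. Both spaces contain $V_{6,4}$, so by
\eqref{sign} they are indefinite at two of the three real places of $F$.
Hence both characters are bounded at the place $\alpha=\exp(2i\pi/9)$ and at
no other, which forces $\phi=1$.

Every element of $G_{t+1}$ thus has the same eigenvalues in the two adjoint
representations. For a twist enclosing the $i$-th boundary component and a
marked point, the set of these eigenvalues is $\{1,r(y_i)^{\pm1}\}$. By
\eqref{ratio} it determines $y_i$. So $\mathbf y=\mathbf y'$.
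\end{proof}

\begin{proof}[Proof of Theorem~\ref{surf}]
Add a marked point of color $0$, which changes nothing. Remove discs around
the points whose color is not $6$, and let $\mathbf x$ be the list of their
colors. Cut each of the $g$ handles along a meridian. The result is a
surface $S_t$, and
$$V(\Sigma)=\bigoplus_{\mathbf y\in C^g}V(\mathbf y,\mathbf y,\mathbf x).$$
By Proposition~\ref{planar} the summands are very large and full. So the
maximal very large full subspaces are sums of summands. The twists about the
meridians preserve each of them. The subgroup preserving each of them is
normal, hence it contains all twists about non-separating curves.

Consider the operator that inserts the longitude of the $i$-th handle with
color $6$. It is a polynomial in the twist about this longitude, because the
four eigenvalues in (T1) are distinct. So it preserves the maximal
subspaces. Each summand has a non-zero part on which the boundary of the
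$i$-th handle has color $0$. On these parts the operator acts as it does for
a closed torus, sending the color $y_i$ to the sum of the colors in
$6\otimes y_i$. This rule links $0$ to $6$, $6$ to $2$, and $2$ to $4$.
Therefore all summands lie in the same maximal subspace, and $V(\Sigma)$ is
full. Since a lattice is preserved, the image is arithmetic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro}]
The space $V$ is anisotropic and large, so (1) follows from Godement's
compactness criterion and Lemma~\ref{normal}. Part (2) is strong
approximation for the full subspace $W$.

For (3), consider the map that forgets the marked points. Its kernel is
normal and has non-trivial projective image, which has finite index by (1).
So the kernel of the projective representation maps onto a subgroup of
finite index of the mapping class group of genus $g$. On the other hand, the
twist about a curve that stays essential after forgetting the points has all
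four eigenvalues of (T1). Indeed, a one-holed torus has a non-zero space for
every boundary color. This twist therefore has projective order $9$. So the
powers of twists lying in the kernel map into the subgroup generated by
ninth powers of twists, which has infinite index for $g\geq2$ by \cite{Fu}.
\end{proof}

\section{Proofs of Theorem~\ref{glue} and of Theorem~\ref{sum}}\label{gen}

Let $\pp$ be a non-dyadic prime of $F$, unramified in $K$. A vector of a
hermitian lattice at $\pp$ is \emph{primitive} if it is non-zero modulo each
prime of $K$ above $\pp$. We recall two facts on unimodular lattices at
$\pp$. In rank at least $2$, every integer of $F_\pp$ is the norm
$\ps xx$ of a primitive vector, because the lattice contains a hyperbolic
plane. In rank at least $3$, the special unitary group is transitive on the
primitive vectors of a given norm, by the integral Witt theorem.

\begin{proof}[Proof of Theorem~\ref{glue}]
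Let the hyperplanes be $a^\perp$ and $b^\perp$, with intersection $W$. Write
$G=\SU(V)$, and $G_x=\SU(x^\perp)$ for the stabilizer of a vector $x$. We
use two observations.
\begin{enumerate}
\item[(a)] If $|\ps xy|^2>\ps xx\ps yy$ at $v_0$, then $x$ and $y$ span a
plane of signature $(1,1)$. As $V$ is large, $\{x,y\}^\perp$ is then
indefinite.
\item[(b)] By the product formula, a non-zero element of $K$ that is close
enough to $0$ in $K\otimes_F\A'$ is as large as we please at $v_0$.
\end{enumerate}

\emph{Step 1: a third hyperplane.} Let $a'$ be the projection of $a$ on
$b^\perp$, so that $b^\perp=Ka'\oplus W$. By strong approximation, choose
$\gamma\in\Gamma\cap G_b$ very close to $1$ in $G_b(\A')$, with
$\gamma a'\notin Ka'$. Put $c=\gamma a$. Then $c^\perp$ is full,
$\{b,c\}^\perp=\gamma W$ is indefinite, and the component $c_0$ of $c$ in
$W$ is non-zero. We have $\ps ca\neq\ps aa$, since otherwise $c-a$ would be
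isotropic. By (b) we may assume that
\begin{equation}\label{far}
|\ps ca|^2>\ps aa^2\quad\text{at }v_0 .
\end{equation}

Choose $w\in W\setminus Kc_0$ of sign opposite to that of $a'$, and then
$u\in W$ orthogonal to $w$ with $\ps cu\neq0$. The plane $E=Ka'+Kw$ is
indefinite and contained in $b^\perp$. The vector $u$ is orthogonal to $E$
and to $a$.

Fix a lattice $L\subset V$. Choose a finite set $S$ of places of $F$,
containing the infinite, dyadic and ramified ones, and a compact open
subgroup $\KK=\prod\KK_\pp$ of $G(\A_f)$, with the following properties.
\begin{itemize}
\item The groups $G_a\cap\KK$, $G_b\cap\KK$ and $G_c\cap\KK$ are contained
in $\Gamma$.
\item For $\pp\notin S$, the lattice $L_\pp$ is unimodular,
$\KK_\pp=\SU(L_\pp)$, and $a,a',b,c,w,u$ belong to $L_\pp$ and have unit
norms.
\end{itemize}
For $\pp\notin S$, the lattice $L_\pp$ then meets $a^\perp$, $b^\perp$, $W$,
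$W^\perp$ and $E$ in unimodular lattices. Put $S'=S\setminus\{v_0\}$. Call
$x\in V$ \emph{admissible} if $x\in\KK c$ and the projection of $x$ on
$a^\perp$ is primitive at every $\pp\notin S$.

\smallskip
\emph{Step 2: an admissible vector $x$ that is close enough to $c$ at the
places of $S'$ belongs to $(G_a\cap\KK)(G_b\cap\KK)c$.}
We construct an intermediate vector $y=y_1+y_0$. Let $y_1\in Ka+Kb$ be
defined by
$$\ps{y_1}a=\ps xa,\qquad\ps{y_1}b=\ps cb,$$
and put $\nu=\ps cc-\ps{y_1}{y_1}$. Outside $S$, both $y_1$ and $\nu$ are
integral. At the places of $S'$, the vector $y_1$ is close to $c-c_0$, and
$\nu$ is close to $\ps{c_0}{c_0}\neq0$.

Consider the sphere $\ps{y_0}{y_0}=\nu$ in $W$. At each place of $S'$ it has
a point close to $c_0$, namely $(\nu/\ps{c_0}{c_0})^{1/2}c_0$. It has a
primitive point at each $\pp\notin S$. It has a point at $v_0$, because $W$
is indefinite. By Hasse--Minkowski it has a rational point, and this point
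is primitive at almost all primes. The group $\SU(W)$ is transitive on the
sphere over each completion. By strong approximation, there is thus a
rational point $y_0$ that is close to $c_0$ at $S'$ and primitive in $L_\pp$
for all $\pp\notin S$.

The vector $y=y_1+y_0$ has the same norm as $c$ and $x$, and it satisfies
$\ps yb=\ps cb$ and $\ps ya=\ps xa$. We claim that, for every finite $\pp$,
$$y\in(G_b(F_\pp)\cap\KK_\pp)\,c\qquad\text{and}\qquad
y\in(G_a(F_\pp)\cap\KK_\pp)\,x .$$
For $\pp\in S$, this holds because $x$ and $y$ are close to $c$, whose
projections on $a^\perp$ and $b^\perp$ have non-zero norm. For
$\pp\notin S$, the projections of $y$ on $a^\perp$ and on $b^\perp$ are
primitive, since $y_0$ is. So are the projection $\gamma a'$ of $c$ on
$b^\perp$, which has unit norm, and the projection of $x$ on $a^\perp$. The
claim follows from local transitivity.

We now apply Lemma~\ref{orbit} in $b^\perp$ and in $a^\perp$. This requires
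$\{b,c\}^\perp$ and $\{a,x\}^\perp$ to be indefinite. The first is
$\gamma W$. For the second, (b) shows that $\ps xa$ is either equal to
$\ps ca$ or very large at $v_0$. In both cases (a) applies, thanks to
\eqref{far}. This completes Step 2.

\smallskip
\emph{Step 3: let $x\in V\cap\KK c$ with $\ps xu\neq0$. There is
$\delta\in\SU(E)\cap\KK$, arbitrarily close to $1$ at $S'$, such that
$\delta x$ is admissible.}
We need $\delta x$ not to be proportional to $a$ modulo any prime $\PP$ of
$K$ outside $S$. If it is proportional, then $\PP$ divides
$\ps{\delta x}u=\ps xu$. So only finitely many primes matter, and they do
not depend on $\delta$.

Let $\PP$ be one of them, lying above $\pp$. In $\SU(E)(F_\pp)\cap\KK_\pp$,
the elements $\delta$ for which $\delta x$ is proportional to $a$ modulo
$\PP$ form either the empty set or a coset of the stabilizer of the line of
$a$ modulo $\PP$. This stabilizer fixes the line of $a'$ in the reduction of
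$E$, so it has index at least $3$. At most two primes lie above $\pp$.
Hence a non-empty open set of elements is suitable at $\pp$, and strong
approximation for $\SU(E)$ provides $\delta$.

\smallskip
\emph{Step 4: conclusion.} Let $g\in G\cap\KK$ be close enough to $1$ at
$S'$. Then $\ps{gc}u\neq0$. By Steps 2 and 3 we have
$\delta gc=\gamma_a\gamma_bc$, with $\gamma_a\in G_a\cap\KK$ and
$\delta,\gamma_b\in G_b\cap\KK$. So $(\gamma_a\gamma_b)^{-1}\delta g$ lies
in $G_c\cap\KK$, and $g\in\Gamma$.

Thus $\Gamma$ contains $G\cap\Omega$ for some open neighborhood $\Omega$ of
$1$ in $G(\A')$. As $G$ is dense in $G(\A')$, the set $G\cap\Omega$
generates $G\cap\langle\Omega\rangle$. The open subgroup
$\langle\Omega\rangle$ contains the real factors of $G(\A')$, which are
connected, and a compact open subgroup of $G(\A_f)$. Hence $\Gamma$ contains
a congruence subgroup of $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sum}]
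Let $W$ and $W'$ be very large full subspaces, with $W'$ contained neither
in $W$ nor in $W^\perp$. It suffices to show that $W$ is properly contained
in a full subspace. Changing the sign of the form if necessary, we assume
that $W$ has signature $(p,q)$ with $p\geq3$ and $q\geq2$. Let
$\pi:W'\to W$ be the orthogonal projection.

Choose a non-zero $z_1\in W'$ as follows. If $q\geq3$, it is arbitrary. If
$q=2$, we ask that $\pi(z_1)$ be zero or positive, which is possible because
$\dim W'>2$. Then choose $z_2\in W'$ of sign opposite to that of $z_1$,
outside $W$ and $W^\perp$. The plane $E=Kz_1+Kz_2$ is indefinite and full.
The space $\pi(E)$ has positive index less than $p$ and negative index less
than $q$. So $W_0=W\cap E^\perp$ is indefinite. It has codimension $s=1$ or
$2$ in $W$, and $\dim W_0\geq3$.

The group $\Gamma\cap\SU(E)$ is irreducible on $E$ and trivial on
$E^\perp$. Since $W$ neither contains $E$ nor is orthogonal to it, some $h$
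in this group satisfies $hW\neq W$. Take $z\in hW\setminus W$. As $h$ fixes
$W_0$, the space $W_0+Kz$ lies in $hW$, and so it is full.

At most one of the two indices of $W_0$ equals $1$. We can therefore choose
a flag $W_0\subset W_1\subset\dots\subset W_s=W$, with steps of dimension
one, in which $W_1$ is large. Suppose that $i<s$ and that $W_i+Kz$ is full.
Then $W_i+Kz$ and $W_{i+1}$ are distinct full hyperplanes of the large space
$W_{i+1}+Kz$, and their intersection $W_i$ is indefinite. By
Theorem~\ref{glue}, $W_{i+1}+Kz$ is full. By induction, $W+Kz$ is full.
\end{proof}

\end{document}
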